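\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\numberwithin{equation}{section}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Op}{Op}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P^1}
\newcommand{\K}{\mathcal K}
\newcommand{\G}{\mathcal G}
\newcommand{\Sch}{\mathcal S}
\newcommand{\m}{\mathfrak m}
\newcommand{\tmu}{\widetilde\mu}
\newcommand{\up}{{\uparrow}}
\newcommand{\dn}{{\downarrow}}

\begin{document}
\title{Eigenfunctions on hyperbolic surfaces with cusps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on a hyperbolic surface of finite area, every nonzero semiclassical measure of Maass cusp forms or Eisenstein series has full support, and that dense geodesics carry at least half of its mass. The proof extends the fractal uncertainty strategy of \cite{DJ,Jin} to trajectories entering the cusps, where porosity fails, and uses Beurling's gap theorem as the uncertainty principle.
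\end{abstract}

\maketitle

\section{Introduction}

Throughout, $M=\Gamma\backslash\mathbb H^2$ is a connected oriented noncompact hyperbolic surface of finite area. Each cusp has coordinates $(x,y)\in\R/\mathbb Z\times(y_0,\infty)$, $y_0\geq2$, in which the metric is $y^{-2}(dx^2+dy^2)$. We extend the height to a smooth function $y:M\to[1,\infty)$ and study solutions of
\begin{equation}\label{e:eq}
-\Delta u=(\tfrac14+r^2)u,\qquad \sup_M y^{-1/2}|u|<\infty,
\end{equation}
as $r\to+\infty$. These include the Maass cusp forms and the Eisenstein series on the critical line. The zeroth Fourier coefficient of $u$ in the $j$-th cusp has the form $\alpha_jy^{1/2+ir}+\beta_jy^{1/2-ir}$. We define the \emph{mass} and the \emph{flux} of $u$ by
\[
N(u):=\int_{\{y\leq r\}}|u|^2,\qquad J(u):=\frac12\sum_j\big(|\alpha_j|^2+|\beta_j|^2\big).
\]
A cusp form has $J(u)=0$ and $N(u)=(1+o(1))\|u\|_{L^2(M)}^2$. An Eisenstein series with the usual normalization has $J(u)=1$.

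Our main estimate says that any open set controls any compact set.

\begin{thm}\label{t:control}
Let $\Omega\subset M$ be open, bounded and nonempty, let $Q\subset M$ be compact, and let $\varepsilon>0$. There exist $C,r_0$ such that every solution of \eqref{e:eq} with $r\geq r_0$ satisfies
\begin{equation}\label{e:control}
\|u\|_{L^2(Q)}^2+J(u)\log r\leq C\|u\|_{L^2(\Omega)}^2+\varepsilon N(u).
\end{equation}
\end{thm}

Taking $\varepsilon$ small gives the following consequence.

\begin{cor}\label{c:lower}
Let $\mathcal F$ be a family of solutions of \eqref{e:eq}. Assume that one of the following holds for all $u\in\mathcal F$, with a fixed $c>0$:
\begin{enumerate}
\item $\|u\|^2_{L^2(Q)}\geq cN(u)$ for a fixed compact set $Q$, that is, there is no total escape of mass;
\item $J(u)\log r\geq cN(u)$.
\end{enumerate}
Then for every nonempty open $\Omega\subset M$ there is $c_\Omega>0$ such that $\|u\|^2_{L^2(\Omega)}\geq c_\Omega N(u)$ for all $u\in\mathcal F$ with $r$ large.
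\end{cor}

In particular, Eisenstein series with $N(u)=O(\log r)$ have mass at least $c_\Omega\log r$ in every open set, with no arithmetic assumption on $\Gamma$.

\subsection{Semiclassical measures}

Let $u_k$ solve \eqref{e:eq} with $r_k\to\infty$ and $N(u_k)=1$, and put $h_k=1/r_k$. After passing to a subsequence,
\begin{equation}\label{e:limit}
\langle\Op_{h_k}(b)u_k,u_k\rangle\to\int_{S^*M}b\,d\mu\quad\text{for }b\in C_c^\infty(T^*M),\qquad J(u_k)\log r_k\to\kappa .
\end{equation}
Here $\Op_h$ is a compactly supported quantization, see \cite[Chapters 5 and 14]{Zw}, and $\kappa$ is finite by Lemma \ref{l:cusp} below. The \emph{semiclassical measure} $\mu$ is invariant under the geodesic flow. Its total mass is at most $1$ and can be smaller, since mass can escape into the cusps.

Theorem \ref{t:control} is deduced from the following statement, in which $\mathcal D\subset S^*M$ is the set of points whose orbit under the geodesic flow is dense.

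\begin{thm}\label{t:dense}
Every limit \eqref{e:limit} satisfies
\begin{equation}\label{e:dense}
\mu(\mathcal D)\geq\mu(S^*M\setminus\mathcal D)+\kappa .
\end{equation}
In particular, either $\supp\mu=S^*M$, or $\mu=0$ and $\kappa=0$.
\end{thm}

Both theorems are unconditional. They do not decide whether $\mu=0$ can occur when $\kappa=0$. That is the separate problem of escape of mass, discussed next.

\subsection{Previous results}

On compact hyperbolic surfaces, Dyatlov--Jin \cite{DJ} proved that semiclassical measures have full support, using the fractal uncertainty principle of Bourgain--Dyatlov \cite{BD}. Jin \cite{Jin} obtained exponential decay for damped waves by this method. Dyatlov--Jin--Nonnenmacher \cite{DJN} extended both results to compact Anosov surfaces, and Fu--Gong--Wang \cite{FGW} treated noncompact covers of compact hyperbolic surfaces. None of these results allows cusps.

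For surfaces with cusps, Zelditch \cite{Ze91} proved equidistribution on average over the spectrum. Results on individual sequences have mostly relied on arithmetic. On the modular surface, Eisenstein series equidistribute by Luo--Sarnak \cite{LS} and Jakobson \cite{Ja}, with local mass of order $\log r$. For Hecke--Maass cusp forms, Lindenstrauss \cite{Li} showed that $\mu$ is a multiple of the Liouville measure, and Soundararajan \cite{So} ruled out escape of mass.

The closest earlier work is the recent paper of Cohen--Li--Tao \cite{CLT} on escape of mass for general finite-area hyperbolic surfaces. It uses the nonlinear uncertainty principle of Cohen--Dyatlov \cite{CD}. We address the complementary question of where the remaining mass lies, and we use neither paper. Any theorem excluding total escape of mass can be inserted in Corollary \ref{c:lower}(1). To our knowledge, full support was not known for arbitrary sequences on any surface with cusps. The question is already nontrivial for Dirichlet eigenfunctions of an ideal polygon, which extend to cusp forms on its double.

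Our starting point is the mechanism of \cite{DJ,Jin}. Trajectories that avoid the control or damping region for a logarithmic time confine a wave to a set with holes in position and to a set with holes in frequency, and an uncertainty principle forbids this. In those papers the two sets are porous. With cusps they are not: if the cusp is at infinity, the set of endpoints of such geodesics is invariant under $x\mapsto x+1$, so its holes have bounded length. We replace porosity by Poincar\'e recurrence, which produces holes at infinitely many scales, and we replace \cite{BD} by Beurling's gap theorem \cite{Ko}. The mass that has escaped is then counted separately.

Several other ingredients have earlier sources. Positive microlocal lifts built from the principal series are due to Wolpert \cite{Wo}, see also \cite{Li,SV}. The use of the Casimir operator to prove flow invariance goes back to Zelditch \cite{Ze87}. The limit object of Section \ref{s:ends} is a covariant joint measurement of position and frequency, in the spirit of \cite{We}. A factor of one half also appears in the bounds of Faure--Nonnenmacher \cite{FN} and Anantharaman--Nonnenmacher \cite{AN}, and in the entropy of cusp excursions \cite{ELMV}.

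\subsection{Organization of the paper}

In Section \ref{s:prelim} we compactify phase space and build wave packets that can be observed at two times, about $\log r$ apart. We then state Theorem \ref{t:key} on the joint law of the two observations. It is proved in Section \ref{s:key}. Roughly, the earlier observation measures position and the later one measures frequency. A non-dense geodesic gives a set with holes at either time. A descending geodesic in a cusp determines the position, and an ascending one determines the frequency. So one of the two observations must see a dense geodesic, or the earlier one must be ascending, or the later one descending. In Section \ref{s:proof} we count these possibilities and obtain Theorems \ref{t:dense} and \ref{t:control}.

\section{Preliminaries}\label{s:prelim}

\subsection{Dynamics on surfaces with cusps}

Let $G=\mathrm{PSL}(2,\R)$ and $X=\Gamma\backslash G$, which we identify with $SM\simeq S^*M$. The Haar measure $dg$ on $X$ is normalized to project to the area measure. The geodesic and horocycle flows are right multiplication by
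\[
a(t)=\begin{pmatrix}e^{t/2}&0\\0&e^{-t/2}\end{pmatrix},\qquad
n(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad
\bar n(x)=\begin{pmatrix}1&0\\x&1\end{pmatrix}.
\]
Their generators are denoted by $H,U_+,U_-$, and $\nabla$ stands for this triple of vector fields. The generator of rotations is $\Theta=U_+-U_-$. We have
\begin{equation}\label{e:comm}
n(x)a(t)=a(t)n(e^{-t}x),\qquad \bar n(x)a(t)=a(t)\bar n(e^tx).
\end{equation}
The function $\nabla\log y$ is bounded, and $|\log y(ga(t))-\log y(g)|\leq|t|+C$.

Conjugate $\Gamma$ so that a given cusp is at infinity with stabilizer $n(\mathbb Z)$. A point $g$ in this cusp has a bottom row $(c,d)$, defined up to sign, and $y(g)=(c^2+d^2)^{-1}$. We compactify $X$ by a single real projective line:
\[
\overline X:=X\sqcup\PP,\qquad
g_i\to\zeta\in\PP\iff y(g_i)\to\infty\text{ and }[c_i:d_i]\to\zeta .
\]
The right action of $G$ extends continuously to $\overline X$, acting on $\PP$ by multiplication of row vectors. The \emph{ascending} and \emph{descending} directions are
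\[
\up:=[0:1],\qquad \dn:=[1:0].
\]
They are the fixed points of $a(t)$ on $\PP$, and all other points of $\PP$ are wandering. The group $n(\R)$ fixes $\up$ and acts simply transitively on $\PP\setminus\{\up\}$. The group $\bar n(\R)$ fixes $\dn$ and acts simply transitively on $\PP\setminus\{\dn\}$.

\begin{lem}\label{l:holes}
Let $\K\subsetneq X$ be closed and invariant under the geodesic flow, and let $z\in X$.
\begin{enumerate}
\item If $I$ is a nonempty open interval, neither $zn(I)$ nor $z\bar n(I)$ is contained in $\K$.
\item If $z$ is backward recurrent, there are a nonempty open interval $I\Subset(0,\infty)$ and $t_i\to\infty$ such that $z\bar n(e^{t_i}I)\cap\K=\emptyset$.
\item If $z\in\K n(\R)$ is forward recurrent, or $z\in\K\bar n(\R)$ is backward recurrent, then $z\in\K$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Take a nonempty open set $V\Subset X\setminus\K$. The points $z\bar n(\xi)a(t)n(x)$ with $\xi\in I$ and $|t|,|x|<1$ form an open set. The geodesic flow is mixing, so for arbitrarily large $t'$ some point $z\bar n(\xi)a(t+t')n(e^{-t'}x)$ lies in $V$. For large $t'$ this gives $z\bar n(\xi)a(t+t')\notin\K$, and so $z\bar n(\xi)\notin\K$. For $n$, reverse time.

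(2) By (1), choose $I$ with $z\bar n(\overline I)\cap\K=\emptyset$. If $za(-t_i)\to z$, then $za(-t_i)\bar n(\overline I)$ misses $\K$ for large $i$. Multiply on the right by $a(t_i)$ and use \eqref{e:comm}.

(3) Let $z=z'n(x)$ with $z'\in\K$, and let $za(t_i)\to z$ with $t_i\to\infty$. Then $z'a(t_i)\to z$ by \eqref{e:comm}, so $z\in\K$. The other case is symmetric.
\end{proof}

\subsection{Eigenfunctions in the cusps}

We use the slowly varying weight
\[
w:=y^{-1/\log r},\qquad \|\phi\|_w^2:=\int_Xw|\phi|^2\,dg,\qquad |\nabla w|\leq\frac{Cw}{\log r}.
\]
From now on $r$ is large, $u$ solves \eqref{e:eq}, and $N(u)=1$. Constants do not depend on $r$ or $u$.

\begin{lem}\label{l:cusp}
We have $J(u)\log r\leq C$ and $\|u\|_w\leq C$. Uniformly in $1\leq\eta<\eta'$,
\begin{equation}\label{e:slab}
\int_{\{r^\eta<y<r^{\eta'}\}}|u|^2=2(\eta'-\eta)J(u)\log r+O(r^{-1}).
\end{equation}
\end{lem}

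\begin{proof}
The zeroth Fourier coefficients contribute $2J(u)(\log(y_2/y_1)+O(r^{-1}))$ to the mass between the heights $y_1$ and $y_2$. Taking $y_1=y_0$ and $y_2=r$ gives the first bound.

For $l\neq0$, the $l$-th Fourier coefficient $v$ is a decaying solution of
\[
v''=\big(4\pi^2l^2-(\tfrac14+r^2)y^{-2}\big)v .
\]
The coefficient on the right exceeds $25$ for $y\geq r/2$. Hence $|v(y+t)|\leq e^{-5t}|v(y)|$ for $y\geq r/2$ and $t\geq0$. The nonzero modes therefore have mass $O(e^{-5r})$ in $\{y>r\}$, which proves \eqref{e:slab}. Summing \eqref{e:slab} over unit intervals of $\eta$ gives $\|u\|_w\leq C$.
\end{proof}

\subsection{Principal series and wave packets}

The principal series representation $\pi=\pi_r$ acts unitarily on $L^2(\R)$, with
\begin{equation}\label{e:rep}
\begin{gathered}
\pi(n(x))f(s)=f(s-x),\qquad \pi(a(t))f(s)=e^{(ir-1/2)t}f(e^{-t}s),\\
\pi(\bar n(x))f(s)=|1-xs|^{2ir-1}f\Big(\frac{s}{1-xs}\Big).
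\end{gathered}
\end{equation}
Thus $U_+=-\partial_s$, $H=ir-\frac12-s\partial_s$ and $U_-=(1-2ir)s+s^2\partial_s$, and
\begin{equation}\label{e:casimir}
H^2+\tfrac12(U_+U_-+U_-U_+)=-\tfrac14-r^2 .
\end{equation}
An orthonormal basis is given by
\[
e_m(s)=c_0(1+s^2)^{ir-1/2}e^{2im\arctan s},\qquad m\in\mathbb Z,
\]
where $c_0>0$ is a normalizing constant. With $R_\pm:=H\mp\frac i2(U_++U_-)$, one computes
\begin{equation}\label{e:ladder}
\Theta e_m=-2im\,e_m,\qquad R_\pm e_m=(ir-\tfrac12\mp m)e_{m\pm1}.
\end{equation}

On functions lifted from $M$ to $X$, the left side of \eqref{e:casimir} is $\Delta$. So, as usual, there are unique functions $\phi_m$ on $X$ with $\phi_0=u$ that satisfy \eqref{e:ladder} in place of $e_m$. By elliptic estimates, each $\phi_m$ and each of its derivatives along $H,U_\pm$ is $O(y^{1/2})$, with constants that may depend on $u$ and $m$. In particular they lie in $L^2(X,w\,dg)$.

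Call a function $b$ on $X$ \emph{admissible} if $|b|+|\nabla b|\leq C_bw$. For such $b$ put
\[
B_{m,m'}(b):=\int_Xb\,\phi_m\overline{\phi_{m'}}\,dg .
\]
The integral of $R_+(b\phi_m\overline{\phi_{m'+1}})$ vanishes and $\overline{R_+}=R_-$. Therefore
\begin{equation}\label{e:rec}
(ir-\tfrac12-m)B_{m+1,m'+1}(b)-(ir-\tfrac12-m')B_{m,m'}(b)=-B_{m,m'+1}(R_+b).
\end{equation}

\begin{lem}\label{l:Phi}
We have $\|\phi_m\|_w^2\leq C(1+|m|r^{-2})$. For smooth vectors $f$ of $\pi$, the function $\Phi f:=\sum_m\langle f,e_m\rangle\phi_m$ satisfies
\begin{equation}\label{e:Phi}
\|\Phi f\|_w\leq C\big(\|f\|+r^{-2}\|\Theta f\|\big),\qquad \Phi(\pi(g')f)(g)=\Phi f(gg').
\end{equation}
\end{lem}

\begin{proof}
Put $N_m=\|\phi_m\|_w^2>0$. By \eqref{e:rec} with $b=w$ and $m=m'$,
\[
|N_{m+1}-N_m|\leq\frac{C\sqrt{N_mN_{m+1}}}{(r+|m|)\log r}.
\]
Hence $|\log N_{m+1}-\log N_m|\leq C((r+|m|)\log r)^{-1}$. Summing and using Lemma \ref{l:cusp}, we get
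\[
N_m\leq C(1+|m|)^{C/\log r}\leq C'(1+|m|r^{-2}).
\]
The weight $w$ is rotation invariant, so the $\phi_m$ are orthogonal in $L^2(X,w\,dg)$. This gives the bound in \eqref{e:Phi}.

By \eqref{e:ladder} and this bound, $\Phi$ is continuous on smooth vectors and commutes with the Lie algebra. Right translations form a strongly continuous group of bounded operators on $L^2(X,w\,dg)$. For $W$ in the Lie algebra, the function $t\mapsto\Phi(\pi(e^{tW})f)(\,\cdot\,e^{-tW})$ therefore has zero derivative. This proves the second assertion.
\end{proof}

Schwartz functions are smooth vectors. For $f\in\Sch=\Sch(\R)$ and $\sigma>0$, put $f_\sigma(s):=\sigma^{-1/2}f(s/\sigma)$. With $Z:=H-ir$, we have
\begin{equation}\label{e:scale}
\begin{gathered}
Zf_\sigma=-(\tfrac12f+sf')_\sigma,\qquad U_+f_\sigma=-\sigma^{-1}(f')_\sigma,\\
U_-f_\sigma=\sigma(1-2ir)(sf)_\sigma+\sigma(s^2f')_\sigma .
\end{gathered}
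\end{equation}
So $\|\Theta f_\sigma\|\leq C_f(\sigma^{-1}+r\sigma)$, and Lemma \ref{l:Phi} gives
\begin{equation}\label{e:bound}
\|\Phi f_\sigma\|_w\leq C\|f\|+C_fr^{-1},\qquad (2r)^{-1}\leq\sigma\leq1 .
\end{equation}
By \eqref{e:rep} and \eqref{e:Phi},
\begin{equation}\label{e:flow}
|\Phi f_{e^t\sigma}(g)|=|\Phi f_\sigma(ga(t))| .
\end{equation}
The \emph{wave packet transform} of $u$ with window $f$ is
\[
\Psi f:=\Phi f_{\sigma_0},\qquad \sigma_0:=(2r)^{-1/2}=e^{-T},\qquad T:=\tfrac12\log(2r).
\]

\subsection{Long time propagation}

By \eqref{e:flow}, the next lemma says that $|\Psi f|^2dg$ is almost invariant under $a(t)$ as long as $T-|t|$ is large. It plays the role of the long time Egorov theorem in \cite{DJ,Jin}. The test function need not have compact support.

\begin{lem}\label{l:egorov}
For admissible $b$, $f\in\Sch$ and $(2r)^{-1}\leq\sigma\leq1$,
\[
\Big|\int_Xb\,|\Phi f_\sigma|^2dg-\int_Xb\,|\Psi f|^2dg\Big|\leq C_bC_f\Big(\sigma+\frac1{r\sigma}\Big).
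\]
\end{lem}

\begin{proof}
We may assume that $b$ is real. Put $\phi=\Phi f_\sigma$. By \eqref{e:casimir},
\[
Z\phi=\frac i{2r}\Big(Z^2+\tfrac12(U_+U_-+U_-U_+)+\tfrac14\Big)\phi .
\]
Using \eqref{e:flow} and then integrating by parts,
\begin{align*}
\sigma\partial_\sigma\int b|\phi|^2&=2\Re\int b\,(Z\phi)\bar\phi
=-\frac1r\Im\int b\,\Big(\big(Z^2+\tfrac12(U_+U_-+U_-U_+)\big)\phi\Big)\bar\phi\\
&=\frac1r\Im\int\Big((Hb)Z\phi+\tfrac12(U_+b)U_-\phi+\tfrac12(U_-b)U_+\phi\Big)\bar\phi .
\end{align*}
The terms in which no derivative falls on $b$ are integrals of $b|Z\phi|^2$ and $b\Re(U_-\phi\,\overline{U_+\phi})$. They are real and drop out. By \eqref{e:scale} and \eqref{e:bound}, the last line is bounded by $C_bC_f(\sigma+(r\sigma)^{-1})$. Integrate against $d\sigma/\sigma$ between $\sigma_0$ and $\sigma$.
\end{proof}

\subsection{The extended semiclassical measure}

Fix a sequence $u_k$ as in \eqref{e:limit}. We pass to subsequences freely and often omit the index $k$. To record the height on the scale $\log r$, put
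\[
Y:=\overline X\times[0,\infty),\qquad \iota_k:X\to Y,\qquad \iota_k(g):=\Big(g,\frac{\log y(g)}{\log r_k}\Big).
\]
Points of $Y$ are written $p=(z,\eta)$, and $G$ acts on the first factor. For $b\in C_c(Y)$ put $b^k:=b\circ\iota_k$. These functions are supported where $w$ is bounded below. Uniformly in $g\in X$, and for $g'$ in a compact set,
\begin{equation}\label{e:almost}
b^k(gg')=\big(b(\,\cdot\,g')\big)^k(g)+o(1).
\end{equation}

A \emph{test function of weight} $d\in\mathbb Z$ is a product $b=b_1(z)\chi(\eta)$, where $\chi\in C_c^\infty([0,\infty))$, $b_1$ is a smooth vector for the action of $G$ on $C(\overline X)$, and $\Theta b_1=2id\,b_1$. Test functions span a dense subspace of $C_c(Y)$. For a test function, $b^k$ is admissible uniformly in $k$.

\begin{lem}\label{l:tmu}
There is a Radon measure $\tmu$ on $Y$ such that, along a subsequence,
\begin{equation}\label{e:tmu}
\int_Xb^k|\Psi f|^2dg\to\|f\|^2\int_Yb\,d\tmu\qquad\text{for all }b\in C_c(Y),\ f\in\Sch .
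\end{equation}
It is invariant under $a(t)$ and has the following properties:
\begin{enumerate}
\item its restriction to $X\times[0,\infty)$ is $\mu\otimes\delta_0$;
\item its restriction to $\PP\times[0,\infty)$ is carried by $\{\up,\dn\}\times[0,\infty)$;
\item $\tmu(\PP\times(2,3])=2\kappa$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $b$ be a test function of weight $d$ and write $B_{m,m'}=B_{m,m'}(b^k)$. This vanishes unless $m-m'=d$. By \eqref{e:rec} and Lemma \ref{l:Phi},
\[
|B_{m+d+1,m+1}-B_{m+d,m}|\leq C/r\qquad\text{for }|m|\leq r^2 .
\]
Hence $|B_{m+d,m}-B_{d,0}|\leq C|m|/r$ for $|m|\leq r^2$. For $|m|>r^2$ the same bound follows directly from Lemma \ref{l:Phi}.

Put $c_m=\langle f_{\sigma_0},e_m\rangle$. Then $\sum m^2|c_m|^2\leq C_fr$ and
\[
\sum_mc_{m+d}\overline{c_m}=\int|f_{\sigma_0}(s)|^2e^{-2id\arctan s}\,ds\to\|f\|^2 .
\]
It follows that
\begin{equation}\label{e:lift}
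\int_Xb^k|\Psi f|^2dg=\sum_mc_{m+d}\overline{c_m}B_{m+d,m}=\|f\|^2B_{d,0}(b^k)+o(1).
\end{equation}
By \eqref{e:bound}, we can choose a subsequence and $\tmu$ so that \eqref{e:tmu} holds for one unit vector $f$. By \eqref{e:lift} and density, it then holds for all $f$. Comparing $f$ with $f_{e^t}$ and using \eqref{e:flow} and \eqref{e:almost} shows that $\tmu$ is invariant.

(1) Suppose $b_1\in C_c^\infty(X)$ and put $h=1/r$. Then $b^k=\chi(0)b_1+o(1)$, and $\phi_d=(1+O(h))(hR_\pm/i)^{|d|}u$, where $\pm$ is the sign of $d$. The map $u\mapsto b_1(hR_\pm/i)^{|d|}u$ preserves rotation invariance, so it is a semiclassical differential operator on $M$ with compactly supported coefficients. Its principal symbol at the unit covector dual to $g$ can be computed in the frame $g$. There $hH/i$ has symbol $1$ and $h(U_++U_-)/i$ has symbol $0$, so the symbol is $b_1(g)$. Since $u$ is microlocalized on $S^*M$, we get $B_{d,0}(b^k)\to\chi(0)\int b_1\,d\mu$.

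(2) This follows from invariance and Poincar\'e recurrence on $\PP\times[0,R]$ for each $R$.

(3) Take $b_1=1$ in \eqref{e:lift}, and use \eqref{e:slab} and (1).
\end{proof}

\subsection{The two ends of a trajectory}\label{s:ends}

For $f,f'\in\Sch$, push the measure $\Psi f\,\overline{\Psi f'}\,dg$ forward to $Y\times Y$ by
\begin{equation}\label{e:ends}
g\longmapsto(p_-,p_+):=\big(\iota_k(ga(-T)),\iota_k(ga(T))\big).
\end{equation}
We write $p_\pm=(z_\pm,\eta_\pm)$. On the preimage of $\{\eta_-\leq R\}$ or of $\{\eta_+\leq R\}$, the weight $w$ is bounded below by a constant depending only on $R$. By \eqref{e:bound} and a diagonal argument over a countable $L^2$-dense subset of $\Sch$, these measures converge along a subsequence, for all $f,f'\in\Sch$, to Radon measures $\m_{f,f'}$. The limit is sesquilinear in $(f,f')$, and
\begin{equation}\label{e:m}
\m_{f,f}\geq0,\qquad \m_{f,f}(\{\eta_\pm\leq R\})\leq C_R\|f\|^2 .
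\end{equation}
Let $f_0,f_1,\dots$ be the orthonormal Hermite functions, and put
\[
P:=\m_{f_0,f_0}.
\]

\begin{lem}\label{l:height}
On $\supp P$ we have $|\eta_+-\eta_-|\leq1$, and $z_\pm\in X$ implies $\eta_\pm=0$. Moreover,
\begin{align*}
z_-\in\PP\setminus\{\up\},\ \eta_->1\quad&\Longrightarrow\quad\eta_+=\eta_--1,\\
z_+\in\PP\setminus\{\dn\},\ \eta_+>1\quad&\Longrightarrow\quad\eta_-=\eta_+-1 .
\end{align*}
\end{lem}

\begin{proof}
Every point of $\supp P$ is a limit of points \eqref{e:ends}. The first two claims follow, since $2T=\log(2r)$ and $y$ is bounded on compact subsets of $X$.

Suppose that $g'=ga(-T)$ tends to $z_-\in\PP\setminus\{\up\}$, and let $(c,d)$ be its bottom row. Then $c^2/(c^2+d^2)$ is bounded below. While the geodesic stays in the cusp, for $t\geq0$,
\[
\log y(g'a(t))=-\log(c^2e^t+d^2e^{-t})=\log y(g')-t+O(1).
\]
If $\eta_->1$, it stays there until $t=2T$. This proves the first implication, and the second is symmetric.
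\end{proof}

Let $\K\subsetneq X$ be closed and invariant under the geodesic flow. Define the Borel sets of \emph{uncontrolled} pasts and futures by
\begin{align*}
\G_-&:=\big(\K n(\R)\cup(\PP\setminus\{\up\})\big)\times[0,\infty),\\
\G_+&:=\big(\K\bar n(\R)\cup(\PP\setminus\{\dn\})\big)\times[0,\infty).
\end{align*}
The set $\G_-$ is invariant under $n(\R)$, and $\G_+$ is invariant under $\bar n(\R)$. They correspond to the undamped words of \cite{Jin}. The main step of the paper is the following.

\begin{thm}\label{t:key}
For every such $\K$ we have $P(\G_-\times\G_+)=0$.
\end{thm}

\section{Uncontrolled trajectories}\label{s:key}

In this section we prove Theorem \ref{t:key}. We write $\hat f$ for the unitary Fourier transform, with kernel $(2\pi)^{-1/2}e^{-is\xi}$.

\subsection{Position and frequency}

We first compute the two marginals of $\m_{f,f}$.

\begin{prop}\label{p:marg}
For $f\in\Sch$ and Borel sets $B\subset Y$,
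\begin{align}
\m_{f,f}(B\times Y)&=\int_\R\tmu\{p:pn(-s)\in B\}\,|f(s)|^2\,ds,\label{e:marg-}\\
\m_{f,f}(Y\times B)&=\int_\R\tmu\{p:p\bar n(\xi)\in B\}\,|\hat f(\xi)|^2\,d\xi.\label{e:marg+}
\end{align}
\end{prop}

\begin{proof}
For $b\in C_c(Y)$, define operators $A_\pm(b)$ on $L^2(\R)$ by
\[
\langle A_\pm(b)f,f'\rangle:=\int b(p_\pm)\,d\m_{f,f'}=\lim_k\int_Xb^k(ga(\pm T))\,\Psi f\,\overline{\Psi f'}\,dg .
\]
The second equality holds because $|\eta_+-\eta_-|$ is bounded on the image of \eqref{e:ends}. By \eqref{e:m}, $\|A_\pm(b)\|\leq C_R\sup|b|$ when $\supp b\subset\{\eta\leq R\}$.

Put $\mathsf T_xf(s)=f(s-x)$ and $\mathsf M_\xi f(s)=e^{-i\xi s}f(s)$. We claim that
\begin{equation}\label{e:weyl}
\Psi f(\,\cdot\,n(\sigma_0x))=\Psi(\mathsf T_xf),\qquad
\|\Psi f(\,\cdot\,\bar n(\sigma_0\xi))-\Psi(\mathsf M_\xi f)\|_w\to0 .
\end{equation}
The first identity follows from \eqref{e:rep} and \eqref{e:Phi}. For the second, $\pi(\bar n(\sigma_0\xi))f_{\sigma_0}$ is the $\sigma_0$-dilate of
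\[
\Big|1-\frac{\xi s}{2r}\Big|^{2ir-1}f\Big(\frac{s}{1-\xi s/(2r)}\Big).
\]
This function tends to $\mathsf M_\xi f$ pointwise and has the same $L^2$ norm, so it converges in $L^2$. The images of $\pi(\bar n(\sigma_0\xi))f_{\sigma_0}$ and $(\mathsf M_\xi f)_{\sigma_0}$ under $\Theta$ have norm $O(r)$ by \eqref{e:scale}. So Lemma \ref{l:Phi} proves the claim.

Since $\sigma_0=e^{-T}$, the relations \eqref{e:comm} give
\begin{align*}
n(\sigma_0x)a(-T)&=a(-T)n(x),& n(\sigma_0x)a(T)&=a(T)n(\sigma_0^2x),\\
\bar n(\sigma_0\xi)a(-T)&=a(-T)\bar n(\sigma_0^2\xi),& \bar n(\sigma_0\xi)a(T)&=a(T)\bar n(\xi).
\end{align*}
We combine these with \eqref{e:weyl}, \eqref{e:almost}, the invariance of $dg$ and the uniform continuity of $b$. The result is
\begin{equation}\label{e:cov}
\begin{aligned}
\mathsf T_x^*A_-(b)\mathsf T_x&=A_-\big(b(\,\cdot\,n(-x))\big),&\mathsf T_x^*A_+(b)\mathsf T_x&=A_+(b),\\
\mathsf M_\xi^*A_-(b)\mathsf M_\xi&=A_-(b),&\mathsf M_\xi^*A_+(b)\mathsf M_\xi&=A_+\big(b(\,\cdot\,\bar n(-\xi))\big).
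\end{aligned}
\end{equation}
Thus $A_-(b)$ is multiplication by a bounded function $q_b^-(s)$, and $A_+(b)$ is a Fourier multiplier $q_b^+(\xi)$. By \eqref{e:cov},
\[
q_b^-(s+x)=q^-_{b(\,\cdot\,n(-x))}(s),\qquad q_b^+(\zeta+\xi)=q^+_{b(\,\cdot\,\bar n(\xi))}(\zeta).
\]
The translates of $b$ depend continuously on $x,\xi$ in the uniform norm. Hence $q_b^\pm$ have uniformly continuous representatives.

It remains to show that $q_b^\pm(0)=\int b\,d\tmu$, and by density we may assume that $b$ is a test function. Take $f\in\Sch$ with $\|f\|=1$ and $0<\delta<1$. By \eqref{e:flow},
\begin{align*}
\langle A_-(b)f_\delta,f_\delta\rangle&=\lim_k\int b^k|\Phi f_\delta|^2,\\
\langle A_+(b)f_{1/\delta},f_{1/\delta}\rangle&=\lim_k\int b^k|\Phi f_{1/(2r\delta)}|^2 .
\end{align*}
By Lemmas \ref{l:egorov} and \ref{l:tmu}, both limits equal $\int b\,d\tmu+O(\delta)$. As $\delta\to0$, the left sides tend to $q_b^-(0)$ and $q_b^+(0)$. Therefore
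\[
q_b^-(s)=\int b(pn(-s))\,d\tmu(p),\qquad q_b^+(\xi)=\int b(p\bar n(\xi))\,d\tmu(p),
\]
which is \eqref{e:marg-} and \eqref{e:marg+}.
\end{proof}

\subsection{Localization to sets with holes}

Put
\[
\K_-:=(\K\cup\{\dn\})\times[0,\infty),\qquad \K_+:=(\K\cup\{\up\})\times[0,\infty).
\]
The measure $\mu$ is finite and invariant, so $\mu$-almost every point is recurrent in both time directions. Lemma \ref{l:holes}(3) and Lemma \ref{l:tmu} then give
\begin{equation}\label{e:carried}
\tmu(\G_\pm\setminus\K_\pm)=0 .
\end{equation}

\begin{lem}\label{l:dist}
For $P$-almost every $\mathbf p=(p_-,p_+)\in\G_-\times\G_+$, there is a nonzero tempered distribution $\Lambda_{\mathbf p}$ on $\R$ with the following properties, for all compact intervals $I$ with rational endpoints:
\begin{enumerate}
\item if $p_-n(I)\cap\K_-=\emptyset$, then $\Lambda_{\mathbf p}(f)=0$ for all $f\in\Sch$ with $\supp f\subset I$;
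\item if $p_+\bar n(-I)\cap\K_+=\emptyset$, then $\Lambda_{\mathbf p}(f)=0$ for all $f\in\Sch$ with $\supp\hat f\subset I$.
\end{enumerate}
\end{lem}

\begin{proof}
For each relatively compact Borel set $B$, the form $\m_{f,f'}(B)$ is positive semidefinite. By the Cauchy--Schwarz inequality, $\m_{f,f_0}$ has a density $V(f)$ with respect to $P$, and
\begin{equation}\label{e:V}
|V(f)|^2P\leq\m_{f,f},\qquad V(f_0)=1 .
\end{equation}
By \eqref{e:m}, $V$ is linear and continuous from $(\Sch,\|\cdot\|_{L^2})$ to $L^2_{\mathrm{loc}}(P)$. In particular $\sum_j(1+j)^{-2}|V(f_j)|^2<\infty$ almost everywhere. At such points,
\[
\Lambda_{\mathbf p}(f):=\sum_j\langle f,f_j\rangle V(f_j)(\mathbf p)
\]
defines a tempered distribution with $\Lambda_{\mathbf p}(f_0)=1$. For each $f\in\Sch$ we have $\Lambda_{\mathbf p}(f)=V(f)(\mathbf p)$ almost everywhere.

Fix $I$ and put $B_I=\{p\in\G_-:pn(I)\cap\K_-=\emptyset\}$. If $s\in I$ and $pn(-s)\in B_I$, then $p\in\G_-\setminus\K_-$. So \eqref{e:marg-} and \eqref{e:carried} give $\m_{f,f}(B_I\times Y)=0$ whenever $\supp f\subset I$. By \eqref{e:V}, $V(f)=0$ almost everywhere on $B_I\times Y$. Apply this to each of the countably many $I$, and to a countable set of $f$ that is dense among Schwartz functions supported in $I$. This proves (1). Property (2) follows in the same way from \eqref{e:marg+}.
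\end{proof}

\subsection{The uncertainty principle}

We use Beurling's gap theorem in the following form \cite[\S VII.A]{Ko}. Let $\nu$ be a finite complex measure on $\R$ that vanishes on intervals $(a_i,b_i)$, where $0<a_1<b_1<a_2<b_2<\cdots$ and
\[
\sum_i\Big(\frac{b_i-a_i}{a_i}\Big)^2=\infty .
\]
If $\hat\nu$ vanishes on a nonempty open interval, then $\nu=0$.

\begin{prop}\label{p:fup}
Let $\Lambda$ be a tempered distribution that vanishes on a nonempty open interval. Let $\xi_0\in\R$, let $I\Subset(0,\infty)$ be a nonempty open interval, and let $t_i\to\infty$. Assume that $\Lambda(f)=0$ whenever $\hat f\in C_c^\infty(\xi_0-e^{t_i}I)$ for some $i$. Then $\Lambda=0$.
\end{prop}

\begin{proof}
Define a tempered distribution $W$ by $W(\hat f(\xi_0-\,\cdot\,))=\Lambda(f)$. It vanishes on each interval $e^{t_i}I$. Its Fourier transform is a reflected and modulated copy of $\Lambda$, so it vanishes on an interval.

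Take nonzero $\psi_1,\psi_2\in C_c^\infty(\R)$ supported in a small neighborhood of $0$. The function $W*\psi_1$ is smooth and of polynomial growth, so $\nu:=(W*\psi_1)\hat\psi_2$ is integrable. It vanishes on $e^{t_i}I'$ for large $i$, where $I'\Subset I$ is a fixed interval. Its Fourier transform is a constant times the convolution of $\hat W\hat\psi_1$ with $\psi_2(-\,\cdot\,)$, so it vanishes on an interval.

After passing to a subsequence, the intervals $e^{t_i}I'$ are disjoint. Beurling's theorem gives $\nu=0$. The zeros of $\hat\psi_2$ are isolated, so $W*\psi_1=0$. Letting $\psi_1$ approach the delta function gives $W=0$.
\end{proof}

\subsection{End of the proof of Theorem \ref{t:key}}

We show that, for almost every $\mathbf p\in\G_-\times\G_+$, the distribution $\Lambda_{\mathbf p}$ satisfies the hypotheses of Proposition \ref{p:fup}.

First consider position. The set $\{s:p_-n(s)\in\K_-\}$ is closed and is not all of $\R$. If $z_-\in X$, this is Lemma \ref{l:holes}(1). If $z_-\in\PP\setminus\{\up\}$, the set is a single point. By Lemma \ref{l:dist}(1), $\Lambda_{\mathbf p}$ vanishes on an interval.

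Next consider frequency. By \eqref{e:marg+}, \eqref{e:carried} and Poincar\'e recurrence, for almost every $\mathbf p$ with $p_+\in\G_+$ we can write
\[
z_+=z\bar n(\xi_0),
\]
where either $z\in\K$ is backward recurrent or $z=\up$. In both cases there are $I\Subset(0,\infty)$ and $t_i\to\infty$ such that $z\bar n(e^{t_i}I)$ misses $\K\cup\{\up\}$. In the first case this is Lemma \ref{l:holes}(2). In the second it holds for any $I$, because $\up\,\bar n(\xi)\in\PP\setminus\{\up\}$ for $\xi\neq0$. Thus $p_+\bar n(-\xi)\notin\K_+$ for $\xi\in\xi_0-e^{t_i}I$. Lemma \ref{l:dist}(2) now gives the remaining hypothesis.

So $\Lambda_{\mathbf p}=0$ for almost every $\mathbf p\in\G_-\times\G_+$. Since $\Lambda_{\mathbf p}$ is also nonzero almost everywhere on this set, the set has $P$-measure zero.\qed

\section{Proof of the theorems}\label{s:proof}

\subsection{Dense geodesics}

Let $\K\subsetneq X$ be closed and invariant. By Lemma \ref{l:height}, on $\supp P$ we have
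\[
p_-\in\G_-,\ \eta_-\leq3\quad\Longrightarrow\quad\eta_+\leq2 .
\]
Indeed, if $\eta_-\leq1$ then $\eta_+\leq\eta_-+1\leq2$. Otherwise $z_-\in\PP\setminus\{\up\}$ and $\eta_+=\eta_--1$. Together with Theorem \ref{t:key}, this gives
\begin{equation}\label{e:count}
P(p_-\in\G_-,\ \eta_-\leq3)\leq P(p_+\notin\G_+,\ \eta_+\leq2).
\end{equation}
The condition on $p_-$ is invariant under $n(\R)$, and the condition on $p_+$ is invariant under $\bar n(\R)$. By Proposition \ref{p:marg}, each side is therefore the $\tmu$-measure of the corresponding subset of $Y$. By \eqref{e:carried} and Lemma \ref{l:tmu}, \eqref{e:count} reads
\[
\mu(\K)+\tmu(\{\dn\}\times[0,3])\leq\mu(X\setminus\K)+\tmu(\{\dn\}\times[0,2]).
\]
All terms are finite. Exchanging the two ends gives the same inequality with $\up$ in place of $\dn$. Adding the two and using Lemma \ref{l:tmu}(2),(3), we obtain
\begin{equation}\label{e:K}
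\mu(\K)+\kappa\leq\mu(X\setminus\K).
\end{equation}

Let $V_1,V_2,\dots$ be a base of nonempty open subsets of $X$. Let $\K_j$ be the set of points whose orbit misses at least one of $V_1,\dots,V_j$. It is closed and invariant. It is a proper subset of $X$, because dense orbits exist. The sets $\K_j$ increase to $X\setminus\mathcal D$, so \eqref{e:K} implies \eqref{e:dense}.

If $\mu\neq0$ or $\kappa>0$, then \eqref{e:dense} gives $\mu(\mathcal D)>0$. The closed invariant set $\supp\mu$ then contains a dense orbit, so it is all of $X$. This proves Theorem \ref{t:dense}.

\subsection{From semiclassical measures to the control estimate}

Suppose that Theorem \ref{t:control} fails. Then there are solutions $u_k$ with $r_k\geq k$ and $N(u_k)=1$ such that
\[
\|u_k\|^2_{L^2(Q)}+J(u_k)\log r_k>k\|u_k\|^2_{L^2(\Omega)}+\varepsilon .
\]
The left side is bounded by Lemma \ref{l:cusp}, so $\|u_k\|_{L^2(\Omega)}\to0$. Pass to a subsequence satisfying \eqref{e:limit}. The measures $|u_k|^2\,d\mathrm{vol}$ converge on compactly supported continuous functions to the projection of $\mu$. Hence
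\[
\mu(S^*_\Omega M)=0,\qquad \mu(S^*_QM)+\kappa\geq\varepsilon .
\]
This contradicts Theorem \ref{t:dense} and proves Theorem \ref{t:control}.

\subsection{Final remarks}

The full support statement and Theorem \ref{t:control} extend to finite-area orbifolds, such as the modular surface and the Hecke triangle surfaces, by lifting to a finite torsion-free cover. On the modular surface they apply to any choice of cusp forms, whether or not they are Hecke eigenfunctions. The order $\log r$ in \eqref{e:control} is sharp there, by \cite{LS}.

The argument passes to a limit before applying the uncertainty principle, so it gives no explicit value for the constant $C$ in \eqref{e:control}. We also do not know whether the term $\varepsilon N(u)$ can be dropped in general. Corollary \ref{c:lower} lists two situations in which it can.

\end{document}
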